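# The logarithmic factors in the sample complexity of Gaussian mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number of samples needed to learn a mixture of $k$ arbitrary Gaussians in $\mathbb R^d$ to accuracy $\varepsilon$ is known to be $kd^2/\varepsilon^2$ up to polylogarithmic factors. We show that these factors cannot be removed. In Hellinger distance we determine the sample complexity up to universal constants, for all $k,d\ge2$ and all small $\varepsilon$. In total variation we determine it unless $1/\varepsilon$ is more than quasi-polynomial in $k$, and within a factor $\log\log(1/\varepsilon)$ in all cases. At any fixed small accuracy the answer is $\Theta(kd^2+kd\log k)$.

## 1. Introduction

Let $\mathcal M_k$ be the set of mixtures of at most $k$ nondegenerate Gaussians on $\mathbb R^d$, with unrestricted weights, means and covariances. We identify distributions with their densities and write
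$$\mathrm{TV}(P,Q)=\tfrac12\|P-Q\|_1,\qquad H^2(P,Q)=\int(\sqrt P-\sqrt Q)^2 .$$
Let $n_{\rm TV}$ be the least number of i.i.d. samples from which some estimator attains TV error at most $\varepsilon$, with probability at least $2/3$, for every $P\in\mathcal M_k$. Define $n_H$ in the same way for $H$.

### Previous results

Ashtiani, Ben-David, Harvey, Liaw, Mehrabian and Plan [1] proved
$$c\,\frac{kd^2}{\varepsilon^2}\le n_{\rm TV}\le \frac{kd^2}{\varepsilon^2}\,\mathrm{polylog}(kd/\varepsilon).$$
A VC-dimension argument gives the incomparable bound $O(k^4d^4/\varepsilon^2)$; see [1]. No logarithm is needed in total variation when $k=1$ or $d=1$; see [1, 3]. This suggests the answer $\Theta(kd^2/\varepsilon^2)$, and to my knowledge the question has remained open.

In Hellinger distance, $\rho$-estimation gives the same rate up to logarithmic factors [6], and Compton and Li [3] give a fast algorithm for $d=1$. Doss, Wu, Yang and Zhou [5] obtained a rate without logarithms for identity covariances and bounded means, with constants depending on $k$.

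### New results

Throughout, $c$, $C$ and $\varepsilon_0$ are positive universal constants, and $c,C$ may change from line to line. We assume $k,d\ge2$ and $0<\varepsilon\le\varepsilon_0$, and we put $L=\log(1/\varepsilon)$.

**Theorem 1.** Up to universal constant factors,
$$n_H\asymp\frac{kd^2\log\log(1/\varepsilon)+kd\log(k/\varepsilon)}{\varepsilon^2}.$$

**Theorem 2.**
$$c\,\frac{kd^2\log\big(2+\min(L,\log k)\big)+kd\log k}{\varepsilon^2}\le n_{\rm TV}\le C\,\frac{kd^2\log L+kd\log k}{\varepsilon^2}.$$

In particular:

- The formula $\Theta(kd^2/\varepsilon^2)$ is false, already in the plane.
- No factor $\log d$ is ever needed.
- For any fixed $a$, the bounds of Theorem 2 match when $L\le(2+\log k)^a$ or $L\le k^{a/d}$.

For smaller $\varepsilon$, I do not determine $n_{\rm TV}$ exactly. The remaining gap is at most $\log\log(1/\varepsilon)$. The estimators take values in $\mathcal M_k$ and are not computationally efficient.

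### The ideas

The starting point is a device of Verzelen and Arias-Castro [9], who studied detection of a two-component mixture with unknown covariance. They hide a thin Gaussian "pancake", of covariance $I-tvv^\top$ with $t$ near 1, in a random direction $v$. The likelihood ratios of different pancakes against $N(0,I)$ have large norms but small inner products, so $v$ is hard to find. Related constructions later gave statistical-query lower bounds [4].

We use this near-orthogonality for density estimation, by superposing $k-1$ pancakes of width about $1/k$. Each encodes order $d\log k$ bits, while one sample reveals only $O(\varepsilon^2)$ bits in total. A full-rank version of the same overlap computation gives the iterated logarithm.

The main new tool for the upper bounds is Lemma 7. It says that for an arbitrary density $Q$, few Gaussians $G$ have a log-likelihood ratio $\log(G/Q)$ whose tail drops steeply. This allows a crude estimate to be refined repeatedly until the excess logarithms disappear.

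## 2. Standard tools

We use $\mathrm{KL}\le\chi^2$, $\mathrm{TV}\le H$, and
$$\frac12\int\frac{(P-Q)^2}{P+Q}\le H^2(P,Q)\le\|P-Q\|_1. \tag{1}$$

**Fano's inequality.** Suppose $S\ge4$ members of $\mathcal M_k$ are pairwise more than $2\varepsilon$ apart, and each has KL divergence at most $\kappa$ from one fixed density. Then at least $(\log S)/(6\kappa)$ samples are needed.

**Codes.** Over an alphabet of size $q\ge16$, there are at least $q^{m/4}$ words of length $m$ that pairwise differ in at least $m/2$ positions. Indeed, each word chosen greedily excludes at most $2^mq^{m/2}$ words.

**Warren's bound** [10]. Any $T\ge M$ real polynomials of degree at most $N$ in $M$ variables have at most $(CNT/M)^M$ sign patterns.

**The Le Cam–Birgé theorem** [2]. Let $\mathcal S$ be a finite set of densities and $V\ge1$. Suppose that for all $x\ge2$, every Hellinger ball of radius $x\varepsilon$ contains at most $e^{Vx^2}$ members of $\mathcal S$. Then $CV/\varepsilon^2$ samples from any $P$ yield $\hat P\in\mathcal S$ with $\mathbb E H^2(P,\hat P)\le C(H^2(P,\mathcal S)+\varepsilon^2)$.

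**Hypercontractivity.** A polynomial $q$ of degree at most 2 in a Gaussian vector satisfies $\|q\|_j\le j\|q\|_2$ for all $j\ge1$.

## 3. Lower bounds

Let $\gamma=N(0,I_d)$. In this section, norms and inner products of functions are taken with respect to $\gamma$.

### 3.1 Many thin pancakes

**Proposition 3.** $n_{\rm TV}\ge ckd\log k/\varepsilon^2$ and $n_H\ge ckd\log(k/\varepsilon)/\varepsilon^2$.

*Proof.* Let $m=k-1$ and $\sigma=\lambda/m$, where $0<\lambda\le\lambda_0$ and $\lambda_0$ is a small constant. Write $x=(y,z)\in\mathbb R\times\mathbb R^{d-1}$. For $\theta=(b,a)\in\mathbb R^d$ with $|\theta|\le1/4$, put $u_\theta(z)=b+\langle a,z\rangle$. Let $G_\theta$ be the Gaussian under which $z\sim N(0,I)$ and $y\mid z\sim N(u_\theta(z),\sigma^2)$. Put
$$\ell_\theta=G_\theta/\gamma,\qquad E_\theta=\{|y-u_\theta(z)|\le2\sigma\}.$$
Then $G_\theta(E_\theta)\ge0.9$ and $\gamma(E_\theta)\le2\sigma$. We claim that
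$$\langle\ell_\theta,\ell_{\theta'}\rangle\le\frac C{\sigma+|\theta-\theta'|},\qquad G_{\theta'}(E_\theta)\le\frac{C\sigma}{\sigma+|\theta-\theta'|}. \tag{2}$$

A normal density with standard deviation $s$ is at most $C/(s+t)$ at distance $t$ from its mean. Under $G_{\theta'}$, the variable $y-u_\theta(z)$ is $N(b'-b,\sigma^2+|a-a'|^2)$. This gives the second bound.

For the first, let $\varphi_s$ be the $N(0,s^2)$ density and $\bar a=(a+a')/2$. Integrating out $y$ gives
$$\langle\ell_\theta,\ell_{\theta'}\rangle\le C\,\mathbb E_z\big[\varphi_{\sqrt2\sigma}(u_\theta-u_{\theta'})\,e^{(u_\theta+u_{\theta'})^2/4}\big]\le C\,\mathbb E_z\big[\varphi_{\sqrt2\sigma}(u_\theta-u_{\theta'})\,e^{2\langle\bar a,z\rangle^2}\big].$$
Up to a bounded constant, the last factor changes the covariance of $z$ to $(I-4\bar a\bar a^\top)^{-1}\succeq I$. What remains is the density at 0 of a normal law with mean $b-b'$ and variance at least $2\sigma^2+|a-a'|^2$. This proves (2).

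In a coordinate plane, take a $\lceil\sqrt m\rceil\times\lceil\sqrt m\rceil$ grid with spacing $h=1/(20\sqrt m)$ and a corner at 0. Around $m$ of its points place $d$-dimensional balls $B_1,\dots,B_m$ of radius $h/4$. For any points $\theta_j\in B_j$ and any $i$,
$$\sum_{j\ne i}|\theta_i-\theta_j|^{-1}\le C\sqrt m/h\le Cm. \tag{3}$$
Fix a large constant $C_0$, and then take $\lambda_0$ small. Each ball contains a $C_0\sigma$-separated set of size at least $(h/(4C_0\sigma))^d\ge(m/\lambda)^{d/2}$. Using these sets as alphabets, choose a code of log-size at least $cmd\log(m/\lambda)$. To a codeword $(\theta_i)$ associate
$$P=(1-w)\gamma+\frac wm\sum_iG_{\theta_i}\in\mathcal M_k .$$
By (2) and (3),
$$\chi^2(P\|\gamma)\le\frac{w^2}{m^2}\Big\|\sum_i\ell_{\theta_i}\Big\|_2^2\le\frac{Cw^2}{m^2}\Big(\frac m\sigma+m^2\Big)\le\frac{Cw^2}\lambda .$$

Let two codewords $(\theta_i)$ and $(\theta_i')$ differ exactly on the set $J$, so $|J|\ge m/2$. Put $E=\bigcup_{i\in J}E_{\theta_i}$. For $j\in J$ we have $G_{\theta_j}(E)\ge0.9$, whereas (2) and (3) give $G_{\theta'_j}(E)\le C/C_0+C\lambda\le0.4$. Hence
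$$P(E)-P'(E)\ge w/4,\qquad P(E)+P'(E)\le4\lambda+2w .$$

For total variation, take $\lambda=\lambda_0$ and $w=9\varepsilon$. For Hellinger distance, take $\lambda=w=800\varepsilon^2$; then (1) and Cauchy–Schwarz give $H^2(P,P')\ge w/192>4\varepsilon^2$. In both cases $\chi^2(P\|\gamma)\le C\varepsilon^2$, and Fano's inequality applies. ∎

### 3.2 Full-rank perturbations

Put $\Lambda=L$ for Hellinger distance and $\Lambda=\min(L,\log k)$ for total variation.

**Proposition 4.** If $d$ exceeds a universal constant, the sample complexity is at least $ckd^2\log(2+\min(d,\Lambda))/\varepsilon^2$.

*Proof.* Let $\rho_0\le\rho\le d^{1/4}$, with $\rho_0$ a large constant, and let $m$ be an integer with $1\le m\le\min(e^{5\rho},k-1)$. Terms $o(1)$ tend to zero as $\rho\to\infty$, uniformly in everything else.

*Construction.* Put $p=\lfloor d/2\rfloor$ and $\beta=e^{-12}/2$. By Hoeffding's inequality and a union bound, there are $v_1,\dots,v_m\in\{\pm p^{-1/2}\}^p$ with $|\langle v_i,v_j\rangle|\le1/\rho$ for $i\ne j$.

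Consider the uniform law on the Frobenius unit sphere of symmetric $p\times p$ matrices. The event $\|W\|_{\rm op}\le C/\sqrt p$ has probability at least $1/2$. Let $\pi$ be the law conditioned on this event. For $W$ in its support, set
$$A_i(W)=\sqrt{2\rho}\,\big(\sqrt{1-\beta}\,\mathrm{diag}(v_i)\oplus\sqrt\beta\,W\big),$$
padded with zeros if $d$ is odd. These matrices satisfy $\|A\|_F^2=2\rho$ and $d\|A\|_{\rm op}^3=o(1)$.

Write $\ell_A=N(0,I+A)/\gamma$ and $t(A,A')=\mathrm{tr}(AA')/(2\rho)$. With $\tilde A=I-(I+A)^{-1}$, we have $\ell_A(x)=\det(I-\tilde A)^{1/2}e^{x^\top\tilde Ax/2}$. Gaussian integration and a second-order expansion of $\log\det$ give, for products of at most four factors,
$$\int\prod_a\ell_{A^{(a)}}\,d\gamma=\exp\Big(\rho\sum_{a<b}t(A^{(a)},A^{(b)})+o(1)\Big). \tag{4}$$

*Moments.* Let $\mathbf W=(W_1,\dots,W_m)\sim\pi^m$, and put
$$\ell_i=\ell_{A_i(W_i)},\qquad Z_{\mathbf W}=\sum_i(\ell_i-\mathbb E\ell_i),\qquad s^2=me^\rho,\qquad \kappa=1+e^{4\rho}/m .$$
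By (4), $\|\ell_i\|_2^2\le2e^\rho$ and $\|\ell_i\|_4^4\le2e^{6\rho}$. For $i\ne j$, (4) and concentration on the sphere give
$$\mathbb E\int\ell_i^2\ell_j^2\,d\gamma\le Ce^{2\rho}\,\mathbb E e^{4\rho\beta\langle W_i,W_j\rangle}\le Ce^{2\rho}.$$
Expand the second and fourth powers of the independent centered sum $Z_{\mathbf W}$ and apply Markov's inequality. With probability at least $1/2$,
$$\|Z_{\mathbf W}\|_2\le Cs,\qquad\|Z_{\mathbf W}\|_4^4\le C\kappa s^4. \tag{5}$$

Call $\mathbf W$ and $\mathbf W'$ *far* if $\|W_i-W_i'\|_F\ge\rho^{-1/4}$ for at least $m/2$ indices. A cap of radius $\rho^{-1/4}$ has $\pi$-measure at most $2(C\rho^{-1/4})^{p(p+1)/2-1}$. So a random tuple fails to be far from a given one with probability at most $e^{-cmd^2\log\rho}$. Greedy selection gives a family $\mathcal W$ of pairwise far tuples satisfying (5), with $\log|\mathcal W|\ge cmd^2\log\rho$.

*Separation.* Let $c_j(A,A')$ be the inner product of the degree-$2j$ Hermite components of the even functions $\ell_A$ and $\ell_{A'}$. The Ornstein–Uhlenbeck operator with correlation $\sqrt z$ maps $\ell_A$ to $\ell_{zA}$. Therefore
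$$\sum_jc_j(A,A')z^j=\det(I-zAA')^{-1/2}=\exp\big(z\rho\,t(A,A')+o(1)\big). \tag{6}$$
This holds for $z\in[0,1]$, and by analytic continuation for complex $|z|\le e^{12}$.

Let $\Pi$ be the projection onto Hermite degrees at least $\rho$. Taking $z=1/2$ in (6) gives
$$\|(I-\Pi)\ell_A\|_2^2\le2(2e)^{\rho/2}=o(e^\rho).$$
If $A=A_i(W)$ and $A'=A_i(W')$ with $\|W-W'\|_F\ge\rho^{-1/4}$, then $t(A,A')\le1-\beta/(2\sqrt\rho)$. By (4), $\langle\ell_A,\ell_{A'}\rangle=o(e^\rho)$, and so $\|\Pi(\ell_A-\ell_{A'})\|_2^2\ge e^\rho$.

If $A=A_i(W)$ and $A'=A_{i'}(W')$ with $i\ne i'$, then $|t(A,A')|\le e^{-12}$. Cauchy's estimate in (6) gives $|c_j|\le2e^{\rho-12j}$, and so $|\langle\Pi\ell_A,\Pi\ell_{A'}\rangle|\le4e^{-5\rho}$. Far tuples therefore satisfy
$$\|Z_{\mathbf W}-Z_{\mathbf W'}\|_2^2\ge\|\Pi(Z_{\mathbf W}-Z_{\mathbf W'})\|_2^2\ge\tfrac12me^\rho-16m^2e^{-5\rho}\ge s^2/4. \tag{7}$$

*The mixtures.* Let $\eta\sqrt m\le1/2$ and $w=\eta m/s\le1/2$. Put
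$$P_{\mathbf W}=\gamma\cdot\Big(1-w+\frac wm\sum_i\ell_i\Big),\qquad \bar P=\mathbb E_{\pi^m}P_{\mathbf W}\ge\gamma/2 .$$
By (5), $\chi^2(P_{\mathbf W}\|\bar P)\le C\eta^2$ on $\mathcal W$. For distinct members of $\mathcal W$, the function $f=(P_{\mathbf W}-P_{\mathbf W'})/\gamma$ satisfies $\eta/2\le\|f\|_2\le C\eta$ and $\|f\|_4^4\le C\kappa\eta^4$, by (5) and (7). Hölder's inequality gives
$$2\,\mathrm{TV}(P_{\mathbf W},P_{\mathbf W'})=\|f\|_1\ge\|f\|_2^3/\|f\|_4^2\ge c\eta/\sqrt\kappa .$$
When $m=1$, put $v=(P_{\mathbf W}+P_{\mathbf W'})/\gamma$, so that $\|(v-2)_+\|_2\le C\eta$. By Cauchy–Schwarz and (1),
$$\|f\|_2^4\le\int\frac{f^2}v\,d\gamma\int f^2v\,d\gamma\le CH^2(P_{\mathbf W},P_{\mathbf W'})\,(\eta^2+\sqrt\kappa\,\eta^3).$$
Thus $H(P_{\mathbf W},P_{\mathbf W'})\ge c\eta$ if $m=1$ and $\eta\sqrt\kappa\le1$.

Let $g=\lfloor k/(m+1)\rfloor$, and take a code of length $g$ over $\mathcal W$. Its log-size is at least $ckd^2\log\rho$. To a codeword associate $g^{-1}\sum_{a\le g}P_{\mathbf W^{(a)}}(\cdot-x_a)\in\mathcal M_k$, where the $x_a$ are fixed translations. By convexity, its KL divergence from $g^{-1}\sum_a\bar P(\cdot-x_a)$ is at most $C\eta^2$. As the $x_a$ move apart, TV and $H^2$ between two such mixtures tend to the averages of their blockwise values. So the separations above persist up to a constant factor.

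*Parameters.* Assume $d\ge\rho_0^4$ and take $\eta=C\varepsilon$ with $C$ large.

- For Hellinger distance, take $m=1$ and $\rho=\min(d^{1/4},L/4)$. Then $\eta\sqrt\kappa\le1$.
- For total variation, take $\rho=\min(d^{1/4},\Lambda/5)$ and $m=\lceil e^{4\rho}\rceil$, so that $\kappa\le2$. If this $\rho$ is below $\rho_0$, take $\rho=\rho_0$ and $m=1$ instead; $\kappa$ is again bounded.

In each case $\eta\sqrt m\le1/2$ for small $\varepsilon_0$. Fano's inequality gives the bound $ckd^2\log\rho/\varepsilon^2$, as required. ∎

For bounded $d$, the conclusion of Proposition 4 follows from Proposition 3. Moreover,
$$d^2\log(2+\Lambda)\le d^2\log(2+\min(d,\Lambda))+d\Lambda,$$
and Proposition 3 covers the term $d\Lambda$. This proves the lower bounds in both theorems.

## 4. The Hellinger upper bound

Put
$$V=kd^2\log L+kd\log(k/\varepsilon),\qquad n=\lceil V/\varepsilon^2\rceil .$$
We use $Cn$ samples to obtain $\mathbb EH^2(P,\hat P)\le C\varepsilon^2$. Rescaling $\varepsilon$ and applying Markov's inequality then proves Theorem 1. Every stage uses fresh samples.

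### 4.1 Boxes and cells

A *box* is the image, under a specified invertible affine map of $\mathbb R^d$, of the family
$$\{N(\mu,\Sigma):|\mu|\le1,\ \tfrac12I\preceq\Sigma\preceq2I\}.$$
In these standard coordinates, we measure distance in a box by the Euclidean (Frobenius) distance between the parameters $(\Sigma^{-1}\mu,\Sigma^{-1})$. A box has dimension at most $2d^2$ and diameter at most $C\sqrt d$. An *$r$-cell* consists of the members of a box within distance $r$ of one member $G_0$, its center.

Let $G$ lie in an $r$-cell with $r\le c$, and put $f=\log(G/G_0)$. Then $f=q-\log\mathbb E_{G_0}e^q$, where $q$ is a centered quadratic polynomial with $\|q\|_{L^2(G_0)}\le Cr$. Hypercontractivity gives $0\le\log\mathbb E_{G_0}e^q\le Cr$ and $\|f\|_{L^j(G_0)}\le Cjr$. Hence, for a universal constant $C_1$,
$$\|f^s/s!\|_{L^j(G_0)}\le(C_1jr)^s\qquad(j,s\ge1). \tag{8}$$
In particular, $\|G-G_0\|_1\le Cr$.

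We will also *round weights at precision $\delta$*, meaning to multiples of $1/\lceil k/\delta\rceil$. This costs at most $\delta$ in $L^1$ and leaves at most $(3k/\delta)^k$ weight vectors.

The first step is a coarse form of the sample compression of [1].

**Lemma 5.** From $n$ samples one can construct $B\le n^{Cd}$ boxes with the following property. Let $\mathcal M^*$ be the set of mixtures of at most $k$ Gaussians from these boxes. There is a random $P^*\in\mathcal M^*$ with $\mathbb E\|P-P^*\|_1\le Ckd/n$.

*Proof.* Let $m=Cd$. For each $m$-subset of the sample, take the box defined by $x\mapsto\hat\mu+\hat\Sigma^{1/2}x$, using the subset's empirical mean and covariance. By standard Gaussian concentration, $m$ samples from one Gaussian produce a box containing it with probability at least $1/2$.

A component of weight $w$ receives $N\sim\mathrm{Bin}(n,w)$ samples. It is therefore missed by all boxes with probability at most $\mathbb E2^{-\lfloor N/m\rfloor}\le2e^{-cwn/m}$. The expected total weight of missed components is at most $Ckm/n$. Delete them and renormalize; if none remains, choose $P^*$ arbitrarily. ∎

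For our choice of $n$,
$$k\log B\le CV,\qquad\mathbb E\|P-P^*\|_1\le C\varepsilon^2/d. \tag{9}$$
One may replace each box by a sufficiently fine finite net. All later selections are then from finite sets, so measurability is not an issue.

### 4.2 From a list to a dominating density

Define $\Delta_K(P,Q)=\int(P-e^KQ)_+$. This is convex in $Q$ and 1-Lipschitz in $P$ for the $L^1$ norm.

**Lemma 6.** Let $\mathcal C$ be a finite set of positive densities and $K\ge3$. From $m$ samples of $P$ one can construct a positive density $Q$ with
$$\mathbb E\Delta_K(P,Q)\le\min_{F\in\mathcal C}\|P-F\|_1+\frac{3\log|\mathcal C|}{Km}.$$

*Proof.* We use the Soft-Bayes update of [7]. Start with the uniform distribution $\pi_1$ on $\mathcal C$, and set
$$Q_i=\sum_F\pi_i(F)F,\qquad\pi_{i+1}(F)=\pi_i(F)\,\frac{Q_i(X_i)+F(X_i)}{2Q_i(X_i)} .$$
Each $\pi_i$ is a probability vector. Output $Q=m^{-1}\sum_{i\le m}Q_i$.

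Fix $F\in\mathcal C$, and put $\tau=\|P-F\|_1$, $R=\min(P,F)$ and $\psi_i=\log\frac{Q_i+F}{2Q_i}$. Since $\pi_{m+1}(F)\le1$, we have $\sum_i\psi_i(X_i)\le\log|\mathcal C|$. Pointwise, $\psi_i\ge-\log2$, $\psi_i\ge\frac12\log(R/Q_i)$, and
$$R\log(R/Q_i)-R+Q_i\ge(K-1)(R-e^KQ_i)_+ .$$
Because $\int(P-R)=\tau/2$, these inequalities give
$$\int P\psi_i\ge\frac{K-1}2\,\Delta_K(R,Q_i)-\frac\tau2 .$$
Average over $i$ and take expectations. Convexity and $\Delta_K(P,Q)\le\Delta_K(R,Q)+\tau/2$ finish the proof. ∎

### 4.3 Few Gaussians are steep

Fix a positive density $Q$. For a Gaussian $G$, let $Y=\log(G/Q)(X)$ with $X\sim G$. Call $G$ *$(T,\delta)$-steep* if, for some real $y$,
$$\Pr(y-T<Y\le y)\ge\Pr(Y>y)+\delta .$$

**Lemma 7.** Let $0<\delta\le1/2$, $T\ge\max(3,\log(1/\delta))$ and $0<r\le1$. The $(T,\delta)$-steep members of any box can be covered by $\delta^{-3}(T/r)^{Cd^2}$ $r$-cells.

*Proof.* Likelihood ratios are affine invariant, so we work in standard coordinates.

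*Step 1: steepness forces large Fourier coefficients away from zero.* Let $b$ equal 1 on $[-1,0]$, vanish outside $[-2,1]$, and be linear in between. Its Fourier transform $\hat b$ is integrable. Put
$$m=\lceil\log_2(1/\delta)\rceil,\qquad a=\frac1{20m},\qquad\zeta(\omega)=\frac{i\omega}{a+i\omega}.$$
Define $h$ by $\hat h=1-\zeta^m$. It is a real linear combination of convolution powers of $ae^{-at}1_{t>0}$, so it is supported on $[0,\infty)$. Since $|\hat h(\omega)|\le\min(2,ma/|\omega|)$, Plancherel's theorem gives $\|h\|_2^2\le4ma/\pi<1/12$. By Cauchy–Schwarz,
$$|b*h(t)|\le\|h\|_2\,\|b1_{(-\infty,t]}\|_2\le\tfrac12\max_{s\le t}b(s).$$
Thus $\phi=b-b*h$ satisfies $\phi\ge b/2$ on $(-\infty,0]$ and $\phi\ge-1/2$ on $(0,\infty)$. For a steep $G$, Fourier inversion gives
$$\frac\delta2\le\mathbb E\,\phi\Big(\frac{Y-y}T\Big)\le\frac1{2\pi}\int|\hat b(\omega)|\,|\zeta(\omega)|^m\,\big|\mathbb Ee^{i\omega Y/T}\big|\,d\omega .$$
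On $|\omega|\le a/2$ we have $|\zeta|^m\le\delta$, so this interval contributes at most $\delta/4$. Elsewhere $|\zeta|\le1$. Rescaling $\omega$, we obtain a probability measure $\nu$ that does not depend on $G$, is supported on $|\omega|\ge\omega_0:=1/(80T^2)$, and satisfies
$$\int|\mathbb Ee^{i\omega Y}|\,\nu(d\omega)\ge2\eta,\qquad\eta:=c\delta. \tag{10}$$

*Step 2: a common reference measure.* For $G=N(\mu,\Sigma)$, write $X=Z+\xi/2$ with independent $Z\sim N(\mu,\Sigma-I/4)$ and $\xi\sim\gamma$. The density of $Z$ is at most $2\cdot4^d$ times that of $N(0,4I)$.

Call a pair $(\omega,z)$ *good for $G$* if
$$\big|\mathbb E_\xi\,(G/Q)^{i\omega}(z+\xi/2)\big|\ge\eta .$$
By (10), with $\omega\sim\nu$, the pair $(\omega,Z)$ is good with probability at least $\eta$. So the good pairs have measure at least $\eta/(2\cdot4^d)$ under $\nu\otimes N(0,4I)$.

*Step 3: near-orthogonality.* Let $G_1,\dots,G_S$ be steep, with $\|\Sigma_j^{-1}-\Sigma_l^{-1}\|_F\ge R:=CT^3$ for $j\ne l$. By Step 2, some pair $(\omega,z)$ with $|\omega|\ge\omega_0$ is good for $S'\ge S\eta/(2\cdot4^d)$ of them.

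The functions $e_j(\xi)=G_j^{i\omega}(z+\xi/2)$ are unit vectors in $L^2(\gamma)$. Let $\lambda_1,\dots,\lambda_d\in[-2,2]$ be the eigenvalues of $\Sigma_j^{-1}-\Sigma_l^{-1}$. For a standard normal $g$ and real $u,v$, we have $|\mathbb Ee^{i(ug^2+vg)}|\le(1+4u^2)^{-1/4}$. Therefore, for $j\ne l$,
$$|\langle e_j,e_l\rangle|\le\prod_s\big(1+\omega_0^2\lambda_s^2/16\big)^{-1/4}\le e^{-c\omega_0^2R^2}\le\eta^2/2 .$$
Each of the $S'$ selected vectors has inner product of modulus at least $\eta$ with the single unit vector $Q^{i\omega}(z+\xi/2)$. Summing them with suitable phases gives $(S'\eta)^2\le S'+S'^2\eta^2/2$. Hence $S'\le2/\eta^2$ and $S\le4^{d+1}\eta^{-3}$.

Take a maximal such family. Since $|\Sigma^{-1}\mu|\le2$ throughout the box, all steep members lie in $S$ parameter balls of radius $R+4$. Within the box, each ball is covered by $(CR/r)^{2d^2}$ $r$-cells. ∎

### 4.4 From a dominating density to a shorter list

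**Lemma 8.** Let $Q$ be a positive density, $0<\delta\le1/2$, $K\ge\max(3,2\log(1/\delta))$ and $0<r\le1$. One can construct a family $\mathcal T$ of tuples, each of at most $k$ $r$-cells, with
$$\log|\mathcal T|\le Ck\big(\log B+d^2\log(K/r)+\log(1/\delta)\big),$$
such that the following holds. Every $F\in\mathcal M^*$ is within $L^1$ distance $C(\Delta_K(F,Q)+\delta)$ of a mixture having one component in each cell of some tuple in $\mathcal T$.

*Proof.* For each integer $j\ge1$, apply Lemma 7 to every box with $T=(j+2)K+1$. Say that the resulting cells have *level* $j$. Let $\mathcal T$ consist of all tuples of at most $k$ such cells whose levels sum to at most $3k$, together with one arbitrary nonempty tuple. There are at most $2^{3k}$ sequences of levels, and each satisfies $\sum_i\log j_i\le3k$. This gives the size bound.

Write $F=\sum_iw_iG_i$ with $w_i>0$. Let $Y_i=\log(w_iG_i/Q)(X)$ with $X\sim G_i$, and put $a_i=\Pr(Y_i>K+1)$. Then
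$$\sum_iw_ia_i\le\int_{F>e^{K+1}Q}F\le2\Delta_K(F,Q). \tag{11}$$
Let $j_i$ be the least integer $j\ge1$ such that
$$\Pr\big(-(j+1)K<Y_i\le K+1\big)\ge a_i+\delta .$$
If $j_i$ exists, then $G_i$ lies in a cell of level $j_i$. If $j_i\ge2$, minimality gives $\Pr(Y_i>-j_iK)\le2a_i+\delta$. If $j_i$ does not exist, then $1\le2a_i+\delta$; we discard that component, at an $L^1$ cost of at most $w_i(2a_i+\delta)$.

We now subsample the remaining components, as in Maurey's method [8]. Independently, let $\chi_i=j_i$ with probability $1/j_i$, and $\chi_i=0$ otherwise. Put $\tilde F=\sum_i\chi_iw_iG_i$. Components with $j_i=1$ are unchanged.

For $j_i\ge2$, split $w_iG_i=f_i+h_i$, where $f_i$ is its restriction to $\{w_iG_i\le e^{-j_iK}Q\}$. Then $\int h_i\le w_i(2a_i+\delta)$. Since $je^{-jK}\le\delta^2$ for all $j\ge1$, we have pointwise
$$\mathbb E\Big|\sum_i(\chi_i-1)f_i\Big|\le\Big(\sum_ij_if_i^2\Big)^{1/2}\le\delta\sqrt{QF}.$$
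Using $\int\sqrt{QF}\le1$, $\mathbb E|\chi_i-1|\le2$ and (11), we obtain
$$\mathbb E\|\tilde F-F\|_1\le\delta+2\sum_iw_i(2a_i+\delta)\le3\delta+8\Delta_K(F,Q).$$
Also $\mathbb E\sum_i\chi_i\le k$. By Markov's inequality, some outcome satisfies both bounds with an extra factor 3. The levels of its retained components sum to $\sum_i\chi_i\le3k$. Normalizing $\tilde F$ at most doubles the error. If $\tilde F=0$, the error bound is at least 1 and the arbitrary tuple suffices. ∎

### 4.5 Iteration

**Lemma 9.** Using $Cn$ samples, one can construct a positive density $Q_1$ and a finite set $\mathcal C_1\subset\mathcal M_k$ such that
$$\mathbb E\Delta_{4L}(P,Q_1)\le C\varepsilon^2,\qquad\mathbb E\min_{F\in\mathcal C_1}\|P-F\|_1\le C\varepsilon^2,\qquad\log|\mathcal C_1|\le CVL .$$

*Proof.* Let $\Gamma\ge2$ be a constant chosen below; $C_2$ and $C_3$ will not depend on it. Let $t_0$ be the largest power of $\Gamma$ not exceeding $d$. For $t=t_0,t_0/\Gamma,\dots,1$, we construct lists $\mathcal C_t$ with
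$$\log|\mathcal C_t|\le C_2\Gamma VLt. \tag{12}$$
Write $\tau_t=\mathbb E\min_{F\in\mathcal C_t}\|P-F\|_1$.

To start, cover all boxes by $(\varepsilon^2/d)$-cells. Let $\mathcal C_{t_0}$ consist of the mixtures of at most $k$ centers, with weights rounded at precision $\varepsilon^2/d$. By (9), its log-size is at most $CV+Ckd^2\log(d/\varepsilon)\le C_2VLd$, so (12) holds. Also $\tau_{t_0}\le C\varepsilon^2/t_0$.

Given $\mathcal C_t$, apply Lemma 6 with $\lceil n/t\rceil$ samples and $K_t=4t^3L$. This gives $Q_t$ with
$$\mathbb E\Delta_{K_t}(P,Q_t)\le\tau_t+C_2\Gamma\varepsilon^2/t. \tag{13}$$
If $t>1$, apply Lemma 8 to $Q_t$ with $K=K_t$ and $r=\delta=\varepsilon^2/t$. For each tuple, take the mixtures of its centers with weights rounded at precision $\delta$. These mixtures form $\mathcal C_{t/\Gamma}$. Its log-size is at most $CV(L+\log t)\le C_2VLt$, which is (12) for $t/\Gamma$.

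Lemma 8 with $F=P^*$, together with (9) and (13), gives
$$\tau_{t/\Gamma}\le C_3\big(\tau_t+\Gamma\varepsilon^2/t\big),$$
where we may take $C_3\ge1$. Choose $\Gamma=2C_3$. Then $u_t=t\tau_t/\varepsilon^2$ satisfies $u_{t/\Gamma}\le u_t/2+C_3$, so $u_1\le C$. Now use (12) and (13) at $t=1$. The iteration uses $\sum_t\lceil n/t\rceil\le4n$ samples. ∎

### 4.6 Local entropy

Put $N=\lceil3L\rceil$ and $r=1/(16C_1N)$. The next proof uses a packing bound for polynomial images; see [11] for related bounds.

**Lemma 10.** Fix at most $k$ $r$-cells and weights $w_i$. Let $\mathcal P$ be the set of mixtures $\sum_iw_iG_i$ with $G_i$ in the $i$-th cell. For $x\ge2$, an $\varepsilon$-separated subset of $\mathcal P$ in a Hellinger ball of radius $x\varepsilon$ has at most $(xL)^{Ckd^2}$ elements.

*Proof.* Let $G_i^0$ be the centers and $P_0=\sum_iw_iG_i^0$. Unmarked norms are in $L^2(P_0)$. By Jensen's inequality, for any functions $h_i$,
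$$\Big\|\sum_i\frac{w_iG_i^0}{P_0}h_i\Big\|_{L^j(P_0)}\le\max_i\|h_i\|_{L^j(G_i^0)}. \tag{14}$$
For $F=\sum_iw_iG_i\in\mathcal P$, put $f_i=\log(G_i/G_i^0)$ and
$$u=\frac F{P_0},\qquad\tilde u=\sum_i\frac{w_iG_i^0}{P_0}\sum_{s=0}^N\frac{f_i^s}{s!}.$$
By (8) and (14), $\|u-\tilde u\|\le2^{-N}\le\varepsilon^2$ and $\|u-1\|_{L^N(P_0)}\le1/8$.

Let $\bar u$ be $u$ clipped to $[1/2,3/2]$. Then $\|u-\bar u\|^2\le2^N8^{-N}\le\varepsilon^4$, and $|\sqrt u-\sqrt{\bar u}|\le\sqrt2\,|u-\bar u|$. The square root is bi-Lipschitz on $[1/2,3/2]$. Hence, for $F,F'\in\mathcal P$,
$$c\|\tilde u-\tilde u'\|-C\varepsilon^2\le H(F,F')\le C\|\tilde u-\tilde u'\|+C\varepsilon^2 .$$

Take $S\ge2$ separated mixtures in the ball. After translation and scaling, their vectors $\tilde u$ become points $y_1,\dots,y_S$ in the unit ball, at mutual distances at least $c/x$.

Let $g$ be standard Gaussian on their span, and let $g_0$ be an independent standard normal. The sign of $\langle g,y\rangle+g_0$ separates $y_j$ from $y_l$ with probability $1/\pi$ times the angle between $(y_j,1)$ and $(y_l,1)$. This probability is at least $c/x$. By a union bound, some $Cx\log S$ affine functionals give all $S$ points different sign patterns.

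Each of these functionals is a polynomial of degree at most $N$ in the coefficients of the quadratics $f_i$. There are at most $M=2kd^2$ coefficients. With $s=(\log S)/M$, Warren's bound gives $s\le\log(CNx(1+s))$. Therefore $s\le C\log(xL)$. ∎

**Proof of the upper bound in Theorem 1.** Apply Lemma 8 to $Q_1$ with $K=4L$, $\delta=\varepsilon^2$ and the above $r$. By (9), $\log|\mathcal T|\le CV$.

For each tuple and each weight vector rounded at precision $\varepsilon^2$, take a maximal $\varepsilon$-separated subset of the corresponding $\mathcal P$. Let $\mathcal S$ be the union of these finite sets. By Lemma 10, a Hellinger ball of radius $x\varepsilon$, $x\ge2$, contains at most
$$|\mathcal T|\,(3k/\varepsilon^2)^k(xL)^{Ckd^2}\le e^{CVx^2}$$
members of $\mathcal S$. By (1), (9) and Lemmas 8 and 9, $\mathbb EH^2(P,\mathcal S)\le C\varepsilon^2$. The Le Cam–Birgé theorem, applied with $Cn$ fresh samples, gives $\mathbb EH^2(P,\hat P)\le C\varepsilon^2$. ∎

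## 5. The total variation upper bound

Put $U=kd^2\log L+kd\log k$. If $L\le\max(d,\log k)$, then $V\le CU$ and Theorem 1 suffices. So assume $L>\max(d,\log k)$, in which case $V\le CLU$.

Run Section 4 with $\sqrt\varepsilon$ in place of $\varepsilon$. This uses at most $CV/\varepsilon\le CU/\varepsilon^2$ samples. It yields $Q\in\mathcal M_k$ and, by Lemma 9, a list $\mathcal C\subset\mathcal M_k$ with
$$\mathbb EH^2(P,Q)\le C\varepsilon,\qquad\mathbb E\min_{F\in\mathcal C}\|P-F\|_1\le C\varepsilon,\qquad\log|\mathcal C|\le CUL^2. \tag{15}$$
For $F,F'\in\mathcal C$, let $f_{F,F'}$ be $(F-F')/(\varepsilon Q)$ clipped to $[-1,1]$. Let $\mathcal F$ be the set of these test functions. They satisfy
$$\int f_{F,F'}\,(F-F')\ge\|F-F'\|_1-\varepsilon. \tag{16}$$

**Lemma 11.** $\mathcal F$ has a $(1/L)$-net in $L^2(Q)$ of size at most $e^{CU}$.

*Proof.* Take $S$ tests at mutual distances at least $1/L$. Let $M=6kd^2$. We may assume $s=(\log S)/M\ge1$.

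Write each Gaussian as $G=c_Ge^{-t_G}$, where $t_G$ is half the squared Mahalanobis distance from its mean. Since $d\le L$, the ellipsoid $E_G=\{t_G\le20L\}$ satisfies $G(E_G^c)\le\varepsilon^3$. For a test $f$, write $F-F'=\sum_{i\le2k}a_iG_i$ with $\sum_i|a_i|=2$, and define
$$e_f=\frac1{\varepsilon Q}\sum_i|a_i|\,G_i\big(\varepsilon^3+1_{E_{G_i}^c}\big).$$
Then $\int e_fQ\le4\varepsilon^2$.

Draw $m=\lceil CL^2\log S\rceil$ points from $Q$. By the multiplicative Chernoff bound and Markov's inequality, some outcome has both of the following properties:

- The $S$ tests are at mutual empirical $L^2$ distances at least $1/(2L)$.
- For at least $S/2$ tests, the empirical mean of $e_f$ is at most $32\varepsilon^2$.

Fix these points and keep those tests.

For a Gaussian $G$, choose among the points in $E_G$ a simplex $x_0,\dots,x_p$ of maximal volume in their affine hull. Put
$$I_G=\Big\{x_0+\sum_jc_j(x_j-x_0):|c_j|\le1\Big\},$$
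or $I_G=\emptyset$ if $E_G$ contains no point. By maximality, $I_G$ contains every sampled point of $E_G$. By the triangle inequality, $t_G\le20L(2d+1)^2\le CL^3$ on $I_G$. There are at most $(m+1)^{d+1}$ possible sets $I_G$.

Define $\tilde G$ to be zero outside $I_G$. On $I_G$, obtain it from $G$ by replacing $e^{-t}$ with its Taylor polynomial of degree $CL^3$, where the constant is large enough to give relative error at most $\varepsilon^3$. Let $\tilde g=\sum_ia_i\tilde G_i/(\varepsilon Q)$, and let $\tilde f$ be $\tilde g$ clipped to $[-1,1]$. At the sampled points, $|f-\tilde f|\le\min(2,e_f)$. So each retained $f$ is within empirical $L^2$ distance $8\varepsilon$ of $\tilde f$.

Fix the $2k$ sets $I_{G_i}$. At each sampled point, $\tilde g$ is then a polynomial of degree at most $CL^3$ in at most $M$ variables, namely the numbers $a_ic_{G_i}$ and the coefficients of the $t_{G_i}$. Compare these $m$ values with a grid of $O(L)$ thresholds that spans $[-1,1]$ with mesh at most $1/(4L)$. Two retained tests with identical comparisons would be at empirical distance at most $1/(4L)+16\varepsilon<1/(2L)$, which is impossible. Warren's bound therefore gives
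$$S/2\le(m+1)^{2k(d+1)}\,(CL^4m/M)^M .$$
Since $m\le CL^2Ms$ and $d\le L$, taking logarithms gives $Ms\le C(U+M\log s)$. Hence $\log S=Ms\le CU$. A maximal separated set is the required net. ∎

**Proof of the upper bound in Theorem 2.** Condition on $Q$ and $\mathcal C$. Take $n'=\lceil U/\varepsilon^2\rceil$ fresh samples, with empirical measure $P_{n'}$. Let $\hat P$ minimize $\max_{f\in\mathcal F}|Ff-P_{n'}f|$ over $F\in\mathcal C$, where $Ff=\int fF$. By (16) and the triangle inequality,
$$\|\hat P-P\|_1\le3\min_{F\in\mathcal C}\|P-F\|_1+2Z+\varepsilon,\qquad Z=\max_{f\in\mathcal F}|P_{n'}f-Pf| .$$

The density $\tilde P=\min(P,4Q)+Q\int(P-4Q)_+$ satisfies $\tilde P\le5Q$ and $\mathrm{TV}(P,\tilde P)\le4H^2(P,Q)$. By coupling each observation, replacing $P$ with $\tilde P$ changes $\mathbb EZ$ by at most $CH^2(P,Q)$.

Under $\tilde P$, write each test as a net point from Lemma 11 plus a remainder. The remainders are bounded by 2, have variance at most $5/L^2$, and number at most $e^{CUL^2}$. Apply Hoeffding's maximal inequality to the net and Bernstein's to the remainders. This gives
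$$\mathbb EZ\le C\Big(H^2(P,Q)+\sqrt{\frac U{n'}}+\frac1L\sqrt{\frac{UL^2}{n'}}+\frac{UL^2}{n'}\Big)\le C\big(H^2(P,Q)+\varepsilon\big).$$
With (15), we obtain $\mathbb E\|\hat P-P\|_1\le C\varepsilon$. Rescaling $\varepsilon$ and applying Markov's inequality completes the proof. ∎
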